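\documentclass[preprint,10pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}

\def\OO{\mathcal{O}}
\def\X{\mathfrak{X}}
\def\AA{\mathbb{A}}
\def\TT{\mathbb{T}}
\def\SS{\mathbb{S}}
\def\kb{\overline{k}}
\def\jj{\mathfrak{j}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{frontmatter}
\title{Purely inseparable resolution of singularities and the Zariski-Riemann space of valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic $p>0$. We show that every variety over $k$ has a birational model whose product with a dense open subset of an affine space is universally homeomorphic to a smooth variety. We deduce that every variety admits a purely inseparable alteration by a regular variety when $[k:k^p]$ is infinite, and that over any $k$ this is so after a purely transcendental extension of the ground field. For $[k:k^p]$ infinite, the Zariski-Riemann space of a function field over $k$ is therefore homeomorphic to a projective limit of regular projective varieties.
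\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $k$ be a field of characteristic $p>0$, let $F$ be a finitely generated extension of $k$, and let $\X$ be the Zariski-Riemann space of the valuation rings of $F$ that contain $k$. Olberding \cite{Olb} studies $\X$ as the projective limit of a dominant system of projective models, and shows how such a system determines the closure operations on $\X$ and the affine schemes inside it. The oldest question about this presentation is whether the models can be chosen regular. Zariski's plan was to uniformize each valuation ring, to retain finitely many models by quasicompactness \cite{Zar}, and to patch these together. In characteristic $p$, resolution has been established in dimension at most three \cite{CP}.

A purely inseparable extension of $F$ does not change the topological space $\X$. So for the topology of $\X$, and for \'etale topology in general, the following statement is as good as resolution. It was raised by Abramovich and Oort \cite[2.9]{AO} and is Conjecture 1.3.1 of Temkin \cite{TemIns}:
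\begin{center}
{\it Every variety admits a purely inseparable alteration by a regular variety.}
\end{center}
Temkin proved the local version, along a single valuation \cite[Theorem 1.3.2]{TemIns}. This gives finitely many regular charts, belonging to different extensions of $F$, but no way to patch them. The known global results all allow separable extensions. De Jong \cite{dJ96,dJ97} constructs a regular alteration $Y\to X$ with an action of a finite group $G$ such that $Y/G\to X$ is purely inseparable. Gabber \cite[Exp.~X]{ILO} makes the degree of a regular alteration prime to a given $\ell\ne p$, and Temkin \cite{TemTame} makes it a power of $p$. What these methods leave is the wildly ramified separable part. (The recent preprint \cite{Tian} puts forward an approach to resolution itself. Nothing below depends on it.)

In this article we remove the wild part, in all dimensions and for all $p$. We prove in Theorems~\ref{main} and~\ref{general}:

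\smallskip
{\it Every variety $X$ has a projective modification $X'$ such that, for some dense open $U\subseteq \AA^N$, the product $X'\times U$ is universally homeomorphic to a smooth variety. The conjecture holds for $X$ whenever $[k:k^p]=\infty$. For arbitrary $k$ it holds for $X$ over some purely transcendental extension $k(t_1,\dots,t_N)$.}
\smallskip

\noindent A given closed subset can be turned into a normal crossings divisor at the same time. We do not prove the conjecture over a perfect field without adjoining variables; see Remark~\ref{limits}. However, the model $X'$ is defined over $k$ itself, and it satisfies Poincar\'e duality with finite coefficients and purity of the branch locus (Corollary~\ref{duality}).

The following situation illustrates the idea. Let $\sigma$ be an automorphism of order $p$ of a smooth affine variety $Y$. Suppose that it is trivial modulo an invariant coordinate $\tau$ and has no fixed point where $\tau\neq 0$. The quotient $Y/\sigma$ may be singular. But if $\sigma$ acts on $Y\times\AA^1$ with $z\mapsto z+\tau$, then the ideal of fixed points is principal, so the quotient is smooth (cf.~\cite{KL}). Moreover, the inertia groups act trivially on the fibers of $Y\times \AA^1\to Y$, so up to universal homeomorphism this smooth quotient is an $\AA^1$-bundle over $Y/\sigma$.

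Section 2 introduces group actions whose inertia is constant along the strata of a boundary divisor. In Section 3 we strengthen de Jong's theorem so that it produces such actions. In Section 4 we construct a vector bundle that replaces the coordinate $z$ for an arbitrary group, and in Section 5 we use it to prove the main theorem. Section 6 contains the applications to the conjecture and to $\X$.

Several of the tools adapt earlier ideas. The ideals in Lemma~\ref{rotation} are variants of the torific ideals of Abramovich and de Jong \cite{AdJ}. The filtrations of Section 4 are modeled on the degeneration of a $p$-group algebra to its graded ring \cite{Qui}, and their tame correction on parabolic bundles \cite{Bis}. The cover in Section 5 is an inseparable counterpart of the covers of Kresch and Vistoli \cite{KV}.

\medskip
{\it Conventions.} Varieties are integral, separated and of finite type. Alterations and modifications are projective. A {\it radicial cover} is a finite surjective radicial morphism, and hence a universal homeomorphism. In Sections 2--5 the field $k$ is perfect, a {\it point} is a $\kb$-point, and local rings are taken over $\kb$. Constructions over $\kb$ that are invariant under the Galois group are descended to $k$ without comment. If a finite group $G$ acts on a variety, $I_y$ denotes the stabilizer of the point $y$. Actions are faithful, except on the base of a family of curves.

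\section{Stratified actions}

A {\it toroidal pair} $(Y,D)$ is a normal variety with a reduced divisor that, \'etale locally over $\kb$, is a toric variety with its boundary \cite{KKMS}. A {\it monomial} at $y$ is a germ of a rational function, in the \'etale topology, that is a unit off $D$. The monomials modulo units form a lattice $M_y$.

\begin{definition}
An action of a finite group $G$ on $(Y,D)$ is {\it stratified} if, for each point $y$, the group $I_y$ acts trivially on $M_y$ and fixes pointwise the stratum through $y$, near $y$.
\end{definition}

For such an action define $\chi_y:I_y\to\Hom(M_y,\kb^{\times})$ by $\chi_y(g)(m)=(gm/m)(y)$. Let $P_y$ be its kernel, and let $\Lambda_y\subseteq M_y$ be the sublattice annihilated by its image.

\begin{lemma}\label{basic}
The following statements hold for a stratified action.
\begin{itemize}
\item[{\rm (1)}] $G$ acts freely off $D$. The group $P_y$ is a $p$-group, and $I_y=P_y\rtimes T$ with $T$ abelian of order prime to $p$. Both $I_y$ and $\chi_y$ are locally constant along strata.
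\item[{\rm (2)}] The action on an equivariant toroidal modification is stratified. If $y'$ is a point of the modification over $y$, then $P_{y'}=P_y$.
\item[{\rm (3)}] If $y'$ is as in {\rm (2)}, or is a point of $Y$ near $y$, then $\Lambda_{y'}$ is the image of $\Lambda_y$ in $M_{y'}$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Off $D$ the stratum is open, so $I_y=1$. In general, the maximal ideal at $y$ is generated by monomials and coordinates of the stratum, so $P_y$ acts unipotently on the cotangent space. An element of $P_y$ of order prime to $p$ is therefore trivial. The Schur-Zassenhaus theorem gives $T$. Local constancy holds because $I_y$ fixes the stratum and the values of $\chi_y$ are roots of unity.

(2) Let $K\subseteq M_y$ consist of the monomials that are units at $y'$, so that $M_{y'}=M_y/K$. The stratum of $y'$ is a torsor over the stratum of $y$ under the torus with character group $K$. An element $g\in I_y$ acts on it through translation by $\chi_y(g)|_K$. Thus $g$ fixes $y'$ if and only if $\chi_y(g)|_K=1$, and then it fixes the whole stratum.

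(3) In the situation of (2), the image of $\chi_{y'}$ consists of the elements of the image of $\chi_y$ that are trivial on $K$. The same is true for $y'$ near $y$, as one sees by choosing the monomials and the coordinates of the stratum to be eigenfunctions for $T$. Now take annihilators.
\end{proof}

By (3), the lattices $\Lambda_y$ define a second integral structure on the cone complex of $(Y,D)$, and this structure is compatible with subdivision.

\begin{lemma}\label{bary}
Suppose that $G$ has a stratified action on a projective toroidal pair of dimension $d$. After an equivariant toroidal modification, $Y$ is smooth, $D$ is a strict normal crossings divisor, $D$ is a union of smooth $G$-stable divisors $D_1,\dots,D_d$, and
\begin{itemize}
\item[$(*)$] for each $y\in D$, the group $P_y$ fixes pointwise some branch of $D$ through $y$.
\end{itemize}
Property $(*)$ persists under further equivariant toroidal modifications.
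\end{lemma}

\begin{proof}
Toroidal pairs have a canonical, hence equivariant, resolution by toroidal blow-ups (\cite{Niz}, \cite[Exp.~VIII]{ILO}). Apply it, and then take the barycentric subdivision. Let $D_i$ be the union of the divisors that correspond to barycenters of $i$-dimensional cones. A point $y'$ over $y$ lies on the divisor of the barycenter of the cone of $y$. The general points of this divisor map to the stratum of $y$, so by Lemma~\ref{basic}(2) they are fixed by $P_y=P_{y'}$. This proves $(*)$. On a further modification, apply Lemma~\ref{basic}(2) to a component of the preimage of the fixed branch.
\end{proof}

When the branches of $D$ at $y$ are labeled by indices $i$, we write $P_{y,i}$ for the group $P_{y'}$ at a general point $y'$ of the $i$-th branch. It is a normal subgroup of $I_y$ contained in $P_y$. Property $(*)$ says that $P_y=P_{y,i}$ for some $i$.

\section{Galois alterations with stratified actions}

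A {\it Galois alteration} $(X',G')\to(X,G)$ is an alteration, equivariant for a surjection $G'\to G$, such that $k(X')^{G'}$ is purely inseparable over $k(X)^G$.

A {\it marked $G$-curve} is an equivariant projective semistable curve $C\to B$, together with a $G$-stable divisor $H$ in its smooth locus that is \'etale over $B$. We require that $B$ be a normal projective variety and that the generic fiber be smooth and geometrically connected. The group may act on $B$ through a quotient. When we pass to a Galois alteration of $B$ for this quotient, we replace $G$ by the fiber product of groups, which acts on the base change of $C$.

We use the following form of semistable reduction \cite[Theorem 2.4]{dJ97}. It also follows from the existence and uniqueness of stable modifications \cite[\S1]{TemSt}.

\begin{theorem}[de Jong]\label{dJ}
Let $X\to B$ be an equivariant morphism of projective $G$-varieties whose generic fiber is a geometrically irreducible curve. Let $Z\subsetneq X$ be closed. Then there are a Galois alteration $B'$ of $B$, a marked $G'$-curve $(C,H)$ over $B'$, and a Galois alteration $(C,G')\to(X,G)$ over $B$, with the following properties. The generic fiber of $C$ is the normalization of the reduced base change of that of $X$. Over a dense open subset of $B'$, the preimage of $Z$ lies in $H$.
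\end{theorem}

A {\it refinement} of $(C,H)$ is a marked $G'$-curve $(C',H')$ over a Galois alteration $B'$ of $B$, with an equivariant birational morphism $C'\to C\times_BB'$, such that $H'$ contains $H$ on the generic fiber. Pulling back to discrete valuation rings gives the usual description of this morphism on fibers. It is an isomorphism except over finitely many points, and the preimage of each of these is a tree of projective lines. The tree is attached at one point if it lies over a smooth point, and at two points if it lies over a node. We call the components of these trees {\it exceptional}.

A point of $C$ is {\it ordinary} if it is smooth in its fiber and not on $H$. Consider the following conditions.
\begin{itemize}
\item[(a)] If $x$ is a node of a fiber, no element of $I_x$ exchanges its branches.
\item[(b)] If $x$ is ordinary, an element of $I_x$ that acts trivially on the tangent line to the fiber acts trivially on the fiber near $x$.
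\item[(c)] Over a dense open subset of $B$, the group $G$ acts freely on $C\smallsetminus H$.
\end{itemize}

Suppose that $C$ satisfies (a). In any refinement, the stabilizer of an exceptional tree fixes each point where the tree is attached. So the refinement satisfies (a), and each exceptional component has a node, leading to a chosen point of attachment, that is fixed by the stabilizer of the component. An automorphism of $\mathbb P^1$ with two fixed points is a homothety. Hence (b) holds at all ordinary points of exceptional components. It follows that conditions (a), (b) and (c) together are inherited by refinements.

\begin{lemma}\label{abc}
Every marked $G$-curve has a refinement satisfying {\rm (a)}, {\rm (b)} and {\rm (c)}.
\end{lemma}

\begin{proof}
Blow up the Fitting ideal of the nonsmooth locus, which is $(u,v)$ at a node $uv=\pi$. Apply Theorem~\ref{dJ} to the blow-up and the preimage of $H$. In the resulting refinement, the tree over a node of $C$ has exactly one component on which $u/v$ is nonconstant, namely the one that maps onto the exceptional line of the blow-up. Every node over a node of $C$ thus has a distinguished branch, leading to this component. Every node over a smooth point has a distinguished branch leading out of its tree. So we may assume (a).

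For each $g\ne1$, choose finitely many effective Cartier divisors on $C$ whose intersection is the fixed scheme $\Fix(g)$. Apply Theorem~\ref{dJ} to $C$, with $Z$ the union of $H$ and all these divisors. The resulting refinement $(C',H')$ satisfies (c).

For (b), let $x'$ be an ordinary point of $C'$ that lies on no exceptional component. Let $x\in C$ be its image, and suppose that some $g\in I_x$ acts nontrivially on the fiber near $x$. Then one of the chosen divisors passes through $x$ without containing the fiber near $x$, and so it is flat over $B$ at $x$. By flatness, $x'$ is a specialization of a point of the generic fiber of the pullback of this divisor. That point lies on $H'$, so $x'\in H'$, a contradiction. Hence $I_{x'}$ acts trivially on the fiber near $x'$.
\end{proof}

An ordinary point $x$ is a {\it rotation point} if $I_x$ acts nontrivially on the tangent line to the fiber. The next lemma removes these points without changing the group.

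\begin{lemma}\label{rotation}
Suppose that $(C,H)$ satisfies {\rm (a)}--{\rm (c)}, and that the inertia groups of the faithful quotient of $G$ acting on $B$ have normal Sylow $p$-subgroups. Then $(C,H)$ has a refinement over a modification of $B$, with the same group, that has no rotation points.
\end{lemma}

\begin{proof}
Let $x$ be ordinary. If $g\in I_x$ has order prime to $p$ and acts trivially on $B$, then $\Fix(g)$ is smooth over $B$ at $x$, so $g=1$ by (c). Hence $I_x$ has a normal Sylow $p$-subgroup. By the Schur-Zassenhaus theorem, every subgroup of $I_x$ of order prime to $p$ lies in a complement to it.

We construct a refinement in which each rotation point $\tilde x$ lies over a rotation point $x$ with $I_{\tilde x}\subsetneq I_x$. The hypotheses persist, so the lemma follows by repeating the construction.

Let $\omega=\omega_{C/B}(H)$. Inertia acts trivially on the fiber of $\omega$ at points of $H$ and, by (a), at nodes. For each subgroup $T\subseteq G$ of order prime to $p$, let $\jj_T\subseteq\OO_C$ be the ideal generated by the $T$-invariant sections of $\omega^{-1}$ over $T$-stable affine open sets.

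We describe $\jj_T$ in the henselization at a point $x$. It depends only on $T\cap I_x$, so suppose that $T\subseteq I_x$. It is generated by the eigenfunctions for the character $\chi$ by which $T$ acts on the fiber of $\omega$ at $x$. If $\chi=1$, it is the unit ideal. Otherwise $x$ is a rotation point, and there is a fiber coordinate $z$ that is a $\chi$-eigenfunction. Restricting to the section $z=0$ shows that
$$\jj_T=(z,\mathfrak a),$$
where $\mathfrak a$ is generated by the $\chi$-eigenfunctions on the base. By (c), $\mathfrak a\neq0$. Note that $\jj_T\subseteq\jj_{T_1}$ whenever $T_1\subseteq T$.

Let $\mathcal J$ be the finite $G$-stable family of all nonempty sums of ideals $\jj_T$. Each member $\jj$ again has the local form $(z,\mathfrak a)$ with $\mathfrak a\ne0$. So $\OO_C/\jj$ is finite over $B$, and its Fitting ideal on $B$ is locally a product of such ideals $\mathfrak a$. Let $\tilde B$ be the normalized blow-up of the product of these Fitting ideals. Then all the ideals $\mathfrak a$ become invertible on $\tilde B$. Let $\tilde C$ be the blow-up of $C\times_B\tilde B$ in the product of the members of $\mathcal J$.

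We check that $\tilde C$ is semistable. At a given point, the members of $\mathcal J$ that are not the unit ideal have the form $(z-s,a)$, with $s$ and $a$ on the base. Their sum is one of them, say $(z,c)$. Blowing it up inserts a projective line with coordinate $w=z/c$, attached by the node $z\cdot w^{-1}=c$. Each other member becomes the product of the exceptional ideal and $(w-s/c,\,a/c)$. These ideals form a smaller family of the same kind, and we continue with them.

Thus $\tilde C$ is a refinement. Its exceptional components over the given point correspond to the distinct nonunit members $\jj=(z-s,a)$. The component of $\jj$ has coordinate $(z-s)/a$, and each member strictly contained in $\jj$ determines a node on it. This node is different from the one leading out of the tree.

Now let $\tilde x$ be a rotation point of $\tilde C$, with image $x\in C$. If $x$ were not a rotation point, all the $\jj_T$ would be trivial at $x$, and $\tilde x$ could not be a rotation point. So $x$ is one. Some $\jj_T$ is then nontrivial at $x$, and $\tilde x$ lies on the component of a member $\jj$.

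Suppose that $I_{\tilde x}=I_x$. The ideal $\jj$ contains $\jj_T$ for some complement $T$ in $I_x$. If $\jj=\jj_T$, then the component has the coordinate $z/m$, where $m$ is a $\chi$-eigenfunction generating $\mathfrak a$, and $T$ fixes this coordinate. If $\jj\ne\jj_T$, then $T$ fixes three points of the component: the point $\tilde x$, the node determined by $\jj_T$, and the node leading out of the tree. In both cases $T$ acts trivially on the component. A $p$-group acts trivially on any tangent line, so $\tilde x$ is not a rotation point. This contradiction proves that $I_{\tilde x}\subsetneq I_x$.
\end{proof}

\begin{theorem}\label{strat}
Let $X$ be a projective variety with an action of a finite group $G_0$, and let $Z_1,\dots,Z_s\subsetneq X$ be closed. There are a Galois alteration $(Y,G)\to(X,G_0)$ and a $G$-stable divisor $D$ on $Y$ such that the action on $(Y,D)$ is stratified, $(Y,D)$ is as in Lemma~\ref{bary}, and the preimage of each $Z_j$ is a union of components of $D$.
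\end{theorem}

\begin{proof}
We use induction on $d=\dim X$, the case $d=0$ being trivial. After blowing up the $Z_j$ and their translates, we may assume that they are supports of Cartier divisors. It is then enough that their preimages lie in $D$.

Choose a subfield of $k(X)^{G_0}$ of transcendence degree $d-1$, and let $B$ be an equivariant projective model of its algebraic closure in $k(X)$. After a modification, $X$ maps to $B$ with geometrically irreducible generic fiber. Apply in turn Theorem~\ref{dJ}, Lemma~\ref{abc}, the induction hypothesis for the base, and Lemma~\ref{rotation}. The hypothesis of the last lemma holds by Lemma~\ref{basic}(1).

We obtain a marked $G$-curve $(C,H)$, over a base that we again call $B$, which is a Galois alteration of $X$ and satisfies (a). By (b) and the absence of rotation points, $I_x$ acts trivially on the fiber near every ordinary point $x$.

By generic flatness there is a finite chain of closed subsets $B=B_0\supsetneq B_1\supsetneq\cdots\supsetneq\emptyset$ such that each $\Fix(g)$ is flat over each reduced scheme $B_j\smallsetminus B_{j+1}$. We choose $B_1$ so large that, over its complement, $C$ is smooth and the preimages of the $Z_j$ lie in $H$. Apply the induction hypothesis to $B$ and the subsets $B_1,B_2,\dots$. This gives $(B',D_{B'})$, and each connected stratum of $B'$ maps into a single $B_j\smallsetminus B_{j+1}$.

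Put $C'=C\times_BB'$, and take as its boundary the union of the preimages of $H$ and $D_{B'}$. This is a toroidal pair, because at a node the equation is $uv=\pi$ with $\pi$ a monomial. We claim that the action is stratified.

Let $g'$ fix $x\in C'$, and let $S$ be the stratum of $B'$ through the image of $x$. Then $g'$ fixes $S$ pointwise. By (a), it acts trivially on $M_x$. If $x$ is a node or a marked point, its stratum is \'etale over $S$, and so $g'$ fixes it near $x$. If $x$ is ordinary, its stratum is open in $C\times_BS$. The fixed scheme of $g'$ in $C\times_BS$ is $\Fix(g)\times_BS$, where $g$ is the image of $g'$ in $G$. This scheme is flat over $S$ and contains the fiber near $x$. By Nakayama's lemma it equals $C\times_BS$ near $x$. This proves the claim, and Lemma~\ref{bary} completes the proof.
\end{proof}

\section{A vector bundle with trivial inertia}

In this section $(Y,D)$ and $G$ are as in Lemma~\ref{bary}. Let $V=k[G]$ be the regular representation, and let $n$ be the prime-to-$p$ part of $|G|$. The group $G$ acts on $V\otimes k(Y)$ in two ways: {\it diagonally}, and {\it linearly}, that is, on the factor $V$ alone.

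\begin{lemma}\label{E1}
After an equivariant toroidal modification of $Y$, which need not be smooth, the following statements hold.
\begin{itemize}
\item[{\rm (1)}] There are $G$-stable effective Cartier divisors $\Delta_1,\dots,\Delta_d$ whose supports have union $D$, with the following property. Put $J(y)=\{i:y\in\Delta_i\}$. The branches of $D$ at $y$ are the supports of the $\Delta_i$ with $i\in J(y)$, and their local equations form a basis of $\Lambda_y$.
\item[{\rm (2)}] There is a locally free submodule $E_1\subseteq V\otimes k(Y)$ of rank $|G|$, stable under the diagonal action. Near each $y$ it is stable under the linear action of $I_y$. For any complement $T\subseteq I_y$, it has a local basis $m_\alpha e_\alpha$, where the $m_\alpha$ are monomials and the $e_\alpha\in V\otimes\kb$ are eigenvectors for $T$.
\item[{\rm (3)}] For $y'$ near $y$, the kernel of the linear action of $P_y$ on the fiber of $E_1$ at $y'$ is $P_{y'}$.
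\end{itemize}
\end{lemma}

\begin{proof}
We begin on the smooth variety $Y$, with local equations $\lambda_i$ for the $D_i$. Near $y$, let $\mathcal M$ be the module spanned by the elements
$$\lambda_{i_1}^{-1}\cdots\lambda_{i_s}^{-1}\,(\sigma_1-1)\cdots(\sigma_s-1)v,\qquad s\ge0,\quad v\in V,\quad y\in D_{i_j},\quad\sigma_j\in P_{y,i_j}.$$
It is finitely generated, since the augmentation ideal of $P_y$ is nilpotent. It is stable under the linear action of $I_y$, since $I_y$ normalizes each $P_{y,i}$. For the same reason, the module defined at a nearby point $y'$ is stable under $P_y$, so the words involving divisors that miss $y'$ add nothing to it. The local definitions therefore agree. They give a coherent sheaf $\mathcal M$, stable under the diagonal action.

The image of the top exterior power of $\mathcal M$ in $k(Y)$ is a fractional ideal generated by monomials. Take its normalized blow-up. There, locally, the wedge of some $|G|$ of our generators generates this ideal. By Cramer's rule these generators form a basis of the module $E_1$ spanned by $\mathcal M$.

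Next subdivide equivariantly, so that all cones become regular for the integral structure given by the $\Lambda_y$ (\cite{KKMS}, \cite{AW}). Finally take the barycentric subdivision for this structure, and label each ray by the dimension of the cone it comes from. Define $\Delta_i$ by the piecewise linear function that equals $1$ on the primitive vectors with label $i$ and $0$ on the others. This gives (1).

The module $E_1$ is spanned by products of monomials with vectors of $V\otimes\kb$, and it is stable under the linear action of $T$. So we may take these vectors to be eigenvectors and extract a basis. This gives (2).

For (3), let $y_0$ be the image of $y'$ in the original $Y$. By Lemma~\ref{basic}(2) and $(*)$, we have $P_{y'}=P_{y_0}=P_{y_0,i}$ for some $i$, unless $y_0\notin D$ and the group is trivial. For $\sigma$ in this group, $(\sigma-1)\mathcal M\subseteq\lambda_i\mathcal M$, so $\sigma$ acts trivially on the fiber at $y'$.

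Conversely, let $\overline V$ be the space of coinvariants of $P_{y'}$ in $V$. At $y_0$, all generators of $\mathcal M$ with $s>0$ vanish in $\overline V\otimes k(Y)$. Hence the fiber of $E_1$ at $y'$ maps onto $\overline V\otimes\kb$, on which $P_y/P_{y'}$ acts faithfully.
\end{proof}

We fix such a $Y$, and label the branches of $D$ by means of the $\Delta_i$. We next extract roots of the boundary. To keep an action of $G$, we do so on a torus bundle.

Let $L\to Y$ be the $\mathbb G_m^d$-torsor of trivializations of the bundles $\OO(\Delta_i)$. The canonical sections of these bundles are $G$-invariant functions $h_1,\dots,h_d$ on $L$. For a power $q$ of $p$, to be chosen in Section 5, let $R$ be the normalization of $L$ in the field obtained by adjoining elements $\tau_i$ with
$$\tau_i^{nq}=h_i\qquad(1\le i\le d).$$
The group $G$ acts on $R$ and fixes the $\tau_i$. The torus $\TT=\mathbb G_m^d$ acts by scaling the $\tau_i$, and the two actions commute.

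\begin{lemma}\label{R}
Let $x\in R$ lie over $y\in Y$, and put $J=J(y)$.
\begin{itemize}
\item[{\rm (1)}] The morphism $\tau:R\to\AA^d$ is smooth. The fibers of $R\to Y/G$ are the orbits of $G\times\TT$.
\item[{\rm (2)}] The stabilizer $\Gamma_x$ of $x$ in $G\times\TT(\kb)$ is an extension of $\mu_n^J\subseteq\TT(\kb)$ by $P_y$. For $i\in J$, the normal subgroup that fixes the divisor $\tau_i=0$ pointwise near $x$ is an extension of the $i$-th factor $\mu_n$ by $P_{y,i}$.
\item[{\rm (3)}] If $\sigma\in P_{y,i}$ and $f\in\OO_{R,x}$, then $\sigma f\equiv f\pmod{\tau_i^q}$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a toric chart at $y$. Write $h_i=m_iv_i$, where $m_i$ is a local equation of $\Delta_i$ and the $v_i$ are fiber coordinates on $L$. Since $nM_y\subseteq\Lambda_y$, each monomial $m$ of the chart can be written on $R$ as
$$m=u_m\tau^{qa(m)},$$
where $u_m$ is a unit and $a(m)\in\mathbb Z^J$ is determined by $m^n=\prod m_i^{a_i(m)}$ in $M_y$. Eliminate the $v_i=\tau_i^{nq}/m_i$. This shows that $R$ has the following \'etale coordinates: the $\tau_i$, the $u_m$ for $m$ in a basis of $M_y$, and coordinates of the stratum of $y$. In particular $\tau$ is smooth, and $\OO_{R,x}$ is a localization of $\OO_L[\tau,u_m]$.

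The points over $y$ are given by the values of the $u_m$ and of the $\tau_i$ with $i\notin J$. An element $g\in I_y$ translates the $u_m$ through $\chi_y(g)$. An element $s\in\TT$ scales the $\tau_i$ and translates the $u_m$ through the character $m\mapsto s^{-qa(m)}$. This action of $\TT$ is transitive, which proves (1).

The image of $\chi_y$ is the annihilator of $\Lambda_y$, and its preimage in $(\kb^\times)^J$ is $\mu_n^J$. This gives the description of $\Gamma_x$, and shows that $\Gamma_x$ is locally constant along strata. The rest of (2) follows by applying this to general points of the divisor $\tau_i=0$.

For (3), note that $\sigma$ fixes the $i$-th branch of $D$ pointwise. A reduced ring has no nontrivial units of $p$-power order. So $\sigma$ also acts trivially on $L$ over this branch, and $\sigma m/m=1$ on the branch for every monomial $m$. The ideal of the branch is generated by monomials, each of which is divisible by $\tau_i^q$ on $R$. Thus the congruence holds on $\OO_L$, for the $u_m$ and for the $\tau_j$.
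\end{proof}

\begin{proposition}\label{E}
There is a $(G\times\TT)$-equivariant vector bundle $E$ of rank $|G|$ on $R$ with the following properties, where $x$, $y$ and $J$ are as in Lemma~\ref{R}.
\begin{itemize}
\item[{\rm (1)}] $\Gamma_x$ acts trivially on the fiber of $E$ at $x$.
\item[{\rm (2)}] In a suitable basis of $E$ near $x$, the group $P_y$ acts by a homomorphism $\rho:P_y\to GL(\kb[\tau])$ whose entries are $c_{\beta\alpha}(\sigma)\tau^{a_\alpha-a_\beta}$. Here $(c_{\beta\alpha}(\sigma))$ is the matrix of $\sigma$ in a basis of $V\otimes\kb$, and $a_\alpha\in\mathbb Z^J$. Only finitely many $\rho$ occur as $x$ and $q$ vary.
\item[{\rm (3)}] Let $J'\subseteq J$. Specialize $\tau_i$ to $0$ for $i\in J'$ and to nonzero values for the other $i$. Then the kernel of the specialization of $\rho$ is the subgroup generated by the $P_{y,i}$ with $i\in J'$.
\end{itemize}
\end{proposition}

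\begin{proof}
We define $E\subseteq V\otimes k(R)$ as a reflexive sheaf, by prescribing it in codimension one. Off the boundary it is $V\otimes\OO_R$.

Consider a component of $\tau_i=0$, and let $\varpi$ be a uniformizer of the divisor of $Y$ below it. Let $V_j$ be the space of those $v\in V\otimes\kb$ for which $\varpi^jv$ lies in $E_1$ at the generic point of that divisor. By Lemma~\ref{E1}(3), the group $P_{y,i}$ acts trivially on $V_j/V_{j-1}$. So by Lemma~\ref{R}(2), the $i$-th factor $\mu_n$ acts on this quotient. Along our component we let $E$ be spanned by the elements
$$\tau_i^{nj+b}v\qquad(j\in\mathbb Z,\ \ 0\le b<n,\ \ v\in V_j)$$
such that the class of $\tau_i^bv$ in $\tau_i^b\otimes V_j/V_{j-1}$ is invariant under $\mu_n$. No choices are involved, so $E$ is equivariant.

Choose $T\subseteq I_y$ and a basis $m_\alpha e_\alpha$ as in Lemma~\ref{E1}(2). The preimage of $T$ in $\Gamma_x$ is a complement to $P_y$, which we identify with $\mu_n^J$. Its $i$-th factor fixes the divisor $\tau_i=0$ pointwise. Let $f_i(\alpha)$ be the order of $m_\alpha$ along the $i$-th branch of $D$. Let $b_i(\alpha)\in[0,n)$ be the integer for which $\tau_i^{b_i(\alpha)}e_\alpha$ is invariant under the $i$-th factor. Put
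$$a_{\alpha,i}=nf_i(\alpha)+b_i(\alpha).$$
The space $V_j$ is spanned by the $e_\alpha$ with $f_i(\alpha)\le j$. Hence the elements $\tau^{a_\alpha}e_\alpha$ form a basis of $E$ in codimension one near $x$, and therefore near $x$. They are invariant under $\mu_n^J$. This proves (2), since we can use one choice of $T$ and of the $e_\alpha$ for each stratum, and the $b_i(\alpha)$ are bounded.

Suppose that $c_{\beta\alpha}(\sigma)\neq0$, where $\sigma\in P_y$. Then $f_i(\beta)\le f_i(\alpha)$, because $\sigma$ preserves $E_1$. The commutator of $\sigma$ with the $i$-th factor $\mu_n$ lies in $P_{y,i}$, so the two commute on $V_j/V_{j-1}$. Thus $f_i(\beta)=f_i(\alpha)$ implies $b_i(\beta)=b_i(\alpha)$. It follows that $a_{\alpha,i}-a_{\beta,i}$ is zero if $f_i(\alpha)=f_i(\beta)$, and positive otherwise.

Let $y'$ be a point near $y$ with $J(y')=J'$. By the last paragraph, the specialization in (3) kills exactly the same entries as does evaluation at $y'$ of the matrix $(c_{\beta\alpha}(\sigma)m_\alpha/m_\beta)$. The two resulting representations are conjugate by a diagonal matrix. Now (3) follows from Lemma~\ref{E1}(3) and $(*)$. Taking $J'=J$ shows that $P_y$ acts trivially on the fiber at $x$, and (1) follows.
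\end{proof}

\section{A smooth cover of the quotient}

We keep the notation of Section 4. For a vector bundle $\mathcal E$ and a power $Q$ of $p$, write $\mathcal E^{(Q)}$ for its pullback by the $Q$-th power Frobenius. Raising coordinates to the $Q$-th power gives a radicial cover $z\mapsto z^{(Q)}$ from the total space of $\mathcal E$ to that of $\mathcal E^{(Q)}$.

\begin{lemma}\label{descent}
Let $\mathcal E$ be a $(G\times\TT)$-equivariant vector bundle on $R$ such that each $\Gamma_x$ acts trivially on the fiber at $x$. Then for large $Q$, the bundle $\mathcal E^{(Q)}$ is equivariantly isomorphic to the pullback of a vector bundle on $Y/G$.
\end{lemma}

\begin{proof}
We use that vector bundles on perfect schemes, and their homomorphisms, satisfy descent for the $v$-topology \cite[Theorem 4.1]{BS}. Finite surjections and smooth surjections are $v$-covers, so $R\to Y/G$ is one.

The morphism $G\times\TT\times R\to R\times_{Y/G}R$ is finite, and it is surjective by Lemma~\ref{R}(1). The equivariant structure is an isomorphism, on its source, between the two pullbacks of $\mathcal E$. By hypothesis this isomorphism takes the same value at points with the same image. Perfect schemes are reduced, so after perfection it descends to $R\times_{Y/G}R$ and satisfies the cocycle condition. Thus $\mathcal E$ descends to the perfection of $Y/G$. The descended bundle and the comparison isomorphism are defined at a finite stage.
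\end{proof}

We now choose $q$. For each homomorphism $\rho:P\to GL(\kb[\tau])$ of Proposition~\ref{E}(2), let
$$\mathcal H_\rho\subseteq\Map(P,\kb[\tau])$$
be the $\kb[\tau]$-algebra generated by the entries of $\rho$, regarded as functions on $P$. Since $V$ is faithful, $\mathcal H_\rho$ contains all functions on $P$ once the $\tau_i$ are inverted. It is spanned by products of monomials in $\tau$ with $\kb$-valued functions.

Blow up determinants as in Lemma~\ref{E1}, and then resolve. We obtain a smooth toric variety $\SS$, with a projective birational toric morphism $\SS\to\AA^d$, on which every $\mathcal H_\rho$ spans a locally free submodule of $\Map(P,\OO_\SS)$. There are only finitely many $\rho$, so $\SS$ can be chosen independently of $q$. We fix $q$ so large that
\begin{equation}\label{q}
\varpi^q\Map(P,\OO_{\SS,w})\subseteq\mathcal H_\rho\,\OO_{\SS,w}
\end{equation}
for every $\rho$ and every toric prime divisor $w$ of $\SS$, with uniformizer $\varpi$.

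Put $R'=R\times_{\AA^d}\SS$, which is smooth over $\SS$. The fan of $\SS$ also defines an equivariant toroidal modification $Y'\to Y$. The variety $R'$ is finite over $L\times_YY'$, and $Y'/G$ is the quotient of $R'$ by $G\times\TT$.

Lemma~\ref{descent} applies to $E$ and to the line bundles $N_i=\tau_i^n\OO_R$. Choose $Q$ large enough for all of them. Twist them by the pullback of a sufficiently ample line bundle on $Y/G$, so that the descended bundles are generated by global sections. The twist has invariant local generators, so it does not affect Proposition~\ref{E}.

Put $r=|G|+d$ and
$$\mathcal E=(E\oplus N_1\oplus\dots\oplus N_d)^{\oplus r}.$$
Let $\AA^N$ be the space of global sections of the descent of $\mathcal E^{(Q)}$. Let $U\subseteq\AA^N$ consist of the sections $t$ that satisfy two conditions at every point of $Y/G$: the $r$ components of $t$ in the descent of $E^{(Q)}$ span the fiber, and for each $i$ some component in the descent of $N_i^{(Q)}$ is nonzero. At a given point these conditions fail in codimension greater than $d$. Since $Y/G$ is projective of dimension $d$, the set $U$ is open and dense.

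Define
$$\widetilde W=\{(x,z,t):\ x\in R',\ z\in\mathcal E_x,\ t\in U,\ z^{(Q)}=t(x)\}.$$
The group $G\times\TT$ acts on $\widetilde W$, and the projection $\widetilde W\to R'\times U$ is an equivariant radicial cover. On the other hand, the sections $t$ generate the bundle, so $\widetilde W$ is open in a bundle of affine spaces over the total space of $\mathcal E$ on $R'$. Hence $\widetilde W$ is smooth over $\SS$.

\begin{lemma}\label{flat}
The morphism $\widetilde W\to\widetilde W/G$ is flat. Consequently $\widetilde W/G$ is smooth over $\SS$.
\end{lemma}

\begin{proof}
Let $A$ be the local ring of $\widetilde W$ at a point lying over $x\in R$ and $y\in Y$. The stabilizer of this point in $G$ is $P=P_y$, and it suffices to show that $A$ is free over $A^P$. Define a ring homomorphism
$$\delta:A\to\Map(P,A),\qquad\delta(a)(\sigma)=\sigma a.$$
Let $\mathcal H=\mathcal H_\rho A$, where $\rho$ belongs to $x$. By the choice of $\SS$, this is a free $A$-module. We claim that $\mathcal H$ is the $A$-span of $\delta(A)$.

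The coordinates of the $E$-components of $z$ form a $|G|\times r$ matrix, which $\sigma$ multiplies by $\rho(\sigma)^{-1}$. By the definition of $U$, this matrix has a right inverse. So the images of its entries under $\delta$ generate exactly the $A$-algebra $\mathcal H$. The other coordinates of $z$, the coordinates of $t$, and the functions on $\SS$ are invariant. Since $\Map(P,A)$ is integral over $\mathcal H$, an element of $\mathcal H$ that is a unit in $\Map(P,A)$ is a unit in $\mathcal H$. So to prove the claim it remains to show that $\delta(f)\in\mathcal H$ for $f\in\OO_{R,x}$.

As $\mathcal H$ is free and $A$ is normal, we may check this at each height one prime $\mathfrak p$ of $A$. If no $\tau_i$ lies in $\mathfrak p$, then $\mathcal H_{\mathfrak p}=\Map(P,A_{\mathfrak p})$. Otherwise $\mathfrak p$ lies over a toric prime divisor $w$ of $\SS$, with uniformizer $\varpi$. Let $P'$ be the normal subgroup generated by the $P_{y,i}$ with $\tau_i\in\mathfrak p$.

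By Proposition~\ref{E}(3), two elements of $P$ define the same homomorphism from $\mathcal H_\rho\OO_{\SS,w}$ to the residue field of $w$ if and only if they lie in the same coset of $P'$. So the idempotents of the Artinian ring
$$\mathcal H_\rho\OO_{\SS,w}\big/\varpi^q\Map(P,\OO_{\SS,w})$$
include the characteristic functions of these cosets. Together with \eqref{q}, this shows that $\mathcal H_{\mathfrak p}$ contains every function that is constant modulo $\varpi^q$ on each coset of $P'$. By Lemma~\ref{R}(3), $\delta(f)$ is such a function. The claim follows.

By Nakayama's lemma, $\mathcal H$ has a basis $\delta(a_1),\dots,\delta(a_s)$. For $a\in A$ there are then unique $c_j\in A$ such that $\sigma a=\sum c_j\,\sigma a_j$ for all $\sigma\in P$. Applying an element of $P$ to these equations and using uniqueness shows that $c_j\in A^P$. Hence the $a_j$ form a basis of $A$ over $A^P$.

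The last assertion of the lemma holds because a morphism is smooth if its composition with a flat surjection of finite type is smooth.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a projective variety over a perfect field $k$ of characteristic $p>0$, and let $Z\subsetneq X$ be closed. Then there are a modification $X'\to X$ with $X'$ normal, a dense open subset $U\subseteq\AA^N_k$, and a radicial cover
$$W\longrightarrow X'\times U$$
such that $W$ is smooth over $k$ and the preimage of $Z$ in $W$ is the support of a strict normal crossings divisor.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{strat} to $X$ with the trivial group, and then make the constructions of Sections 4 and 5. The group $G\times\TT$ is linearly reductive up to a finite group, and $\widetilde W$ is affine over $(Y'/G)\times U$. Let $W$ be the relative spectrum of the invariants. The $Q$-th power of a function on $\widetilde W$ is a function on $R'\times U$, so $W$ is a radicial cover of $(Y'/G)\times U$.

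The field $k(Y)^G$ is purely inseparable over $k(X)$. Intersecting the structure sheaf of $Y'/G$ with $k(X)$ therefore defines a normal modification $X'$ of $X$, of which $Y'/G$ is a radicial cover. So $W\to X'\times U$ is a radicial cover.

It remains to study the quotient of $\overline W=\widetilde W/G$ by $\TT$. By Lemma~\ref{flat}, $\overline W$ is smooth, and the preimages of the toric divisors of $\SS$ are smooth and meet transversally.

By the definition of $U$, the variety $\overline W$ is covered by $\TT$-stable open sets on which, for each $i$, a coordinate $u_i$ of one of the $N_i$-components of $z$ is a unit. The function $u_i$ is $G$-invariant, and $\TT$ acts on it through the $n$-th power of the $i$-th character, up to sign. Such an open set is therefore of the form $\TT\times^{\TT[n]}W_0$, where $W_0$ is defined by $u_1=\dots=u_d=1$. The map $\TT\times W_0\to\overline W$ is \'etale, since $p\nmid n$. So $W_0$ is smooth with transversal boundary divisors, and $W$ is locally $W_0/\TT[n]$.

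Each toric prime divisor $w$ of $\SS$ determines a cocharacter of $\TT$, and hence a subgroup $\mu_n(w)\subseteq\TT[n]$ that fixes $w$ pointwise. The cocharacter involves only those indices $i$ for which $\tau_i$ vanishes on $w$. So by Lemma~\ref{R}(2), $\mu_n(w)$ fixes every point of $R'/G$ lying over $w$. Since $\widetilde W\to R'\times U$ is bijective, it also fixes every point of $\overline W$ over $w$.

As $\SS$ is smooth, the stabilizer in $\TT[n]$ of a point of $\SS$ is the direct product of the groups $\mu_n(w)$ for the divisors $w$ through that point. It follows that the stabilizer of a point of $W_0$ is the same product, with each factor acting by reflections in the corresponding boundary divisor. These groups have order prime to $p$. Hence $W_0/\TT[n]$ is smooth, and the images of the boundary divisors are smooth and meet transversally.

Finally, the preimage of $Z$ in $Y$ is the support of a Cartier divisor contained in $D$. Its preimage in $W$ is therefore a union of boundary components.
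\end{proof}

\section{The Zariski-Riemann space as a limit of regular models}

Now let $k$ be an arbitrary field of characteristic $p>0$. We call a variety $X'$ {\it topologically smooth} if, for some dense open $U\subseteq\AA^N_k$, the product $X'\times U$ has a radicial cover that is smooth over a finite purely inseparable extension of $k$.

\begin{theorem}\label{general}
Let $X$ be a variety over $k$, and let $Z\subsetneq X$ be closed. There is a modification $X'\to X$ with the following properties.
\begin{itemize}
\item[{\rm (1)}] $X'$ is normal and topologically smooth.
\item[{\rm (2)}] For some $N$, the base change of $X'$ to $k(t_1,\dots,t_N)$ has a regular radicial cover.
\item[{\rm (3)}] If $[k:k^p]=\infty$, then $X'$ itself has a regular radicial cover. In particular, $X$ admits a purely inseparable alteration by a regular variety.
\end{itemize}
In {\rm (2)} and {\rm (3)}, the preimage of $Z$ in the cover is the support of a strict normal crossings divisor.
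\end{theorem}

\begin{proof}
By Chow's lemma and passage to a projective closure, we may assume that $X$ is projective. Apply Theorem~\ref{main} to the reduced base change of $X$ to the perfect closure of $k$. All the resulting data are defined over a finite purely inseparable extension $k'$ of $k$. As in the proof of that theorem, we intersect the structure sheaf of the model with $k(X)$ to obtain $X'$.

We now have a radicial cover $W\to X'\times U$ with $W$ smooth over $k'$. This proves (1). The generic fiber of $W\to U$ is a localization of $W$, so it is regular. This proves (2).

For (3), choose a finitely generated subfield $k_0\subseteq k'$ over which the smooth variety $W$, its boundary divisors and the morphism $W\to\AA^N$ are defined. The space $\Omega_{k'/k_0}$ has infinite dimension. So there are $c_1,\dots,c_N\in k'$ and $k_0$-derivations $\partial_1,\dots,\partial_N$ of $k'$ with $\partial_jc_i=\delta_{ij}$. Adding $p$-th powers to the $c_i$ preserves these equations, and $k'^p$ is infinite. We may therefore assume that $c=(c_1,\dots,c_N)$ lies in $U$.

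The $\partial_j$ extend to derivations of $\OO_W$ that kill the functions defined over $k_0$. The fiber $W_c$ is defined by the functions $t_i-c_i$, and $\partial_j(t_i-c_i)=-\delta_{ij}$. So at each point of $W_c$ these functions are part of a regular system of parameters of $W$. The same argument applies on every intersection of boundary divisors. Hence $W_c$ is regular, and the boundary meets it in a strict normal crossings divisor.

Finally, $W_c\to X'$ is a radicial cover. So $W_c$ is irreducible, and its function field is purely inseparable over $k(X)$.
\end{proof}

Following \cite[\S3]{Olb}, we allow the function field of a projective model of a field extension to be a proper subfield. A collection of projective models is a {\it dominant system} if any two projective models are dominated by one of its members. Let $F^{\rm perf}$ denote the perfect closure of $F$.

\begin{corollary}\label{ZR}
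Let $F$ be a finitely generated extension of $k$, with Zariski-Riemann space $\X$.
\begin{itemize}
\item[{\rm (1)}] The normal topologically smooth projective models with function field $F$ form a dominant system. As a locally ringed space, $\X$ is their projective limit.
\item[{\rm (2)}] If $[k:k^p]=\infty$, then the regular projective models of $F^{\rm perf}/k$ form a dominant system. Their projective limit is the Zariski-Riemann space of $F^{\rm perf}/k$, which is homeomorphic to $\X$.
\end{itemize}
\end{corollary}

\begin{proof}
Any two projective models are dominated by a third, whose function field we may assume contains $F$. Apply Theorem~\ref{general} to the third model, and then use \cite[Proposition 3.3]{Olb}. Valuation rings of $F$ extend uniquely to $F^{\rm perf}$, which gives the homeomorphism.
\end{proof}

Thus, over the fields in (2), Temkin's finite system of regular charts can be replaced by a single regular projective variety. Over every field, the models in (1) have the \'etale properties expected of a resolution. We record two of these. For comparison, the quotient singularities left by de Jong's theorem give the first only with rational coefficients, and do not give the second.

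\begin{corollary}\label{duality}
Let $a:X'\to\Spec k$ be a normal topologically smooth variety of dimension $d$.
\begin{itemize}
\item[{\rm (1)}] For every $m$ prime to $p$, we have $Ra^!(\mathbb Z/m)\cong\mathbb Z/m(d)[2d]$. Hence $X'$ satisfies Poincar\'e duality with coefficients in $\mathbb Z/m$.
\item[{\rm (2)}] If a finite separable extension of $k(X')$ is unramified at every prime divisor of $X'$, then the normalization of $X'$ in it is \'etale over $X'$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $W\to X'\times U$ be as in the definition. Since this map is a universal homeomorphism, it identifies the two \'etale sites.

(1) The projection $X'\times U\to X'$ is smooth and surjective. Comparison with $W$ shows that the pullback of $Ra^!(\mathbb Z/m)[-2d]$ is $\mathbb Z/m(d)$. So this complex is a locally constant sheaf of rank one. It is isomorphic to $\mathbb Z/m(d)$ on a dense open set, and hence everywhere, because $X'$ is normal.

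(2) The normalization is \'etale outside a closed subset of codimension at least two. By the Zariski-Nagata purity theorem, its pullback extends to a finite \'etale cover of $W$, and hence of $X'\times U$. This cover is the product of the normalization with $U$. So the normalization is \'etale.
\end{proof}

\begin{remark}\label{limits}
The morphism $W\to U$ is not generically smooth in general. The proof of Theorem~\ref{general}(3) uses derivations of the ground field to find a regular fiber, and a perfect field has none. So our method does not give a regular radicial cover of $X'$ over a perfect field, and the conjecture as stated remains open there, and more generally when $[k:k^p]$ is finite. By Theorem~\ref{main}, the perfect case would follow if the factor $U$ could be cancelled, possibly after a further modification of $X'$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AdJ} D.~Abramovich, A.~J.~de Jong, Smoothness, semistability, and toroidal geometry, J. Algebraic Geom. 6 (1997), 789--801.

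\bibitem{AO} D.~Abramovich, F.~Oort, Alterations and resolution of singularities, in: Resolution of Singularities, Progr. Math. 181, Birkh\"auser, 2000, 39--108.

\bibitem{AW} D.~Abramovich, J.~Wang, Equivariant resolution of singularities in characteristic 0, Math. Res. Lett. 4 (1997), 427--433.

\bibitem{BS} B.~Bhatt, P.~Scholze, Projectivity of the Witt vector affine Grassmannian, Invent. Math. 209 (2017), 329--423.

\bibitem{Bis} I.~Biswas, Parabolic bundles as orbifold bundles, Duke Math. J. 88 (1997), 305--325.

\bibitem{CP} V.~Cossart, O.~Piltant, Resolution of singularities of arithmetical threefolds, J. Algebra 529 (2019), 268--535.

\bibitem{ILO} L.~Illusie, Y.~Laszlo, F.~Orgogozo (eds.), Travaux de Gabber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents, Ast\'erisque 363--364 (2014).

\bibitem{dJ96} A.~J.~de Jong, Smoothness, semi-stability and alterations, Publ. Math. IH\'ES 83 (1996), 51--93.

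\bibitem{dJ97} A.~J.~de Jong, Families of curves and alterations, Ann. Inst. Fourier 47 (1997), 599--621.

\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford, B.~Saint-Donat, Toroidal Embeddings I, Lecture Notes in Math. 339, Springer, 1973.

\bibitem{KL} F.~Kir\'aly, W.~L\"utkebohmert, Group actions of prime order on local normal rings, Algebra Number Theory 7 (2013), 63--74.

\bibitem{KV} A.~Kresch, A.~Vistoli, On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map, Bull. London Math. Soc. 36 (2004), 188--192.

\bibitem{Niz} W.~Nizio\l, Toric singularities: log-blow-ups and global resolutions, J. Algebraic Geom. 15 (2006), 1--29.

\bibitem{Olb} B.~Olberding, Affine schemes and topological closures in the Zariski-Riemann space of valuation rings, arXiv:1409.5113.

\bibitem{Qui} D.~Quillen, On the associated graded ring of a group ring, J. Algebra 10 (1968), 411--418.

\bibitem{TemSt} M.~Temkin, Stable modification of relative curves, J. Algebraic Geom. 19 (2010), 603--677.

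\bibitem{TemIns} M.~Temkin, Inseparable local uniformization, J. Algebra 373 (2013), 65--119.

\bibitem{TemTame} M.~Temkin, Tame distillation and desingularization by $p$-alterations, Ann. of Math. 186 (2017), 97--126.

\bibitem{Tian} C.~Tian, Resolution of singularities in positive characteristic: Frobenius-Hasse towers and exceptional-history descent, arXiv:2608.20066.

\bibitem{Zar} O.~Zariski, The compactness of the Riemann manifold of an abstract field of algebraic functions, Bull. Amer. Math. Soc. 50 (1944), 683--691.

\end{thebibliography}

\end{document}
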